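\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\BB}{\mathcal B}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\ve}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemm}[theor]{Lemma}
\newtheorem{coroll}[theor]{Corollary}
\newtheorem*{theora}{Theorem A}
\newtheorem*{theorb}{Theorem B}
\theoremstyle{remark}
\newtheorem{rem}[theor]{\bf Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Symmetrization and uniform rectifiability]{Gradients of Single Layer Potentials and Uniform Rectifiability via Symmetrization}
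\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be an $n$-AD-regular measure with compact support in $\R^{n+1}$, and let $T_\mu$ be the gradient of the single layer potential of a divergence form elliptic operator with real H\"older coefficients. Prat, Puliatti and Tolsa proved that $T_\mu$ is bounded in $L^2(\mu)$ exactly when $\mu$ is uniformly $n$-rectifiable. We give a short proof of this theorem. It rests on an identity which expresses the $L^2$ norm of the codimension $1$ Riesz transform as a square function measuring the failure of dilation invariance. The identity plays in every dimension the role that Menger curvature plays in the plane. We do not use the theorem of Nazarov, Tolsa and Volberg on the Riesz transform, which is recovered as a special case.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we give a short proof of a theorem of Prat, Puliatti and Tolsa \cite{PPT}, which characterizes uniform rectifiability in codimension $1$ in terms of gradients of single layer potentials. For the Laplacian, the statement is the codimension $1$ case of the David-Semmes problem on the Riesz transform. That case was settled in the plane by Mattila, Melnikov and Verdera \cite{MMV}, using Menger curvature, and in higher dimensions by Nazarov, Tolsa and Volberg \cite{NTV}, through a long argument based on the maximum principle. Our proof uses neither result, but it is modelled on the planar one.

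Let $n\ge1$ and let $\mu$ be a Borel measure in $\R^{n+1}$ whose support $E$ has positive diameter. We call $\mu$ \emph{$n$-AD-regular} if
$$C_0^{-1}r^n\le\mu(B(x,r))\le C_0r^n\quad\text{for $x\in E$ and $0<r\le\diam E$.}$$
Such a measure is comparable to $\HH^n|_E$. It is \emph{uniformly $n$-rectifiable} if there are $\theta,M>0$ such that, for the same $x$ and $r$, some $M$-Lipschitz image of a ball of radius $r$ in $\R^n$ covers a subset of $B(x,r)$ of $\mu$-measure at least $\theta r^n$.

Let $A(\cdot)$ be a real $(n+1)\times(n+1)$ matrix, not necessarily symmetric. We assume that there are $\Lambda,C_h,\alpha>0$ such that, for all $x,y,\xi,\eta\in\R^{n+1}$,
\begin{gather}
\Lambda^{-1}|\xi|^2\le A(x)\xi\cdot\xi,\qquad A(x)\xi\cdot\eta\le\Lambda|\xi||\eta|,\label{ell}\\
|A(x)-A(y)|\le C_h|x-y|^\alpha.\label{hol}
\end{gather}
Let $\EE_A(x,y)$ be the fundamental solution of $L_A=-\Div(A\nabla\,\cdot\,)$, and put
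$$T_{\mu,\ve}f(x)=\int_{|x-y|>\ve}\nabla_x\EE_A(x,y)\,f(y)\,d\mu(y).$$
As usual, ``$T_\mu$ is bounded in $L^2(\mu)$'' means that $\sup_{\ve>0}\|T_{\mu,\ve}\|_{L^2(\mu)\to L^2(\mu)}<\infty$. The result we prove is \cite[Theorem 1.1]{PPT}.

\begin{theor}\label{teo1}
Suppose that $A$ satisfies \eqref{ell} and \eqref{hol}, and that $\mu$ is an $n$-AD-regular measure in $\R^{n+1}$ with compact support. Then $T_\mu$ is bounded in $L^2(\mu)$ if and only if $\mu$ is uniformly $n$-rectifiable.
\end{theor}

The ``if'' part is due to Conde-Alonso, Mourgoglou and Tolsa \cite{CMT}. The difficulty lies in the ``only if'' part, of which we know two earlier proofs. The one in \cite{PPT} adapts the scheme of \cite{NTV}. It involves alternating layers of flat and non-BAUP cubes, a reflection of the coefficients, several approximating measures, and a variational argument. Later, Molero, Mourgoglou, Puliatti and Tolsa \cite{MMPT} showed, for a wider class of coefficients, that $T_\mu$ is bounded if and only if the Riesz transform is. This yields Theorem \ref{teo1} once \cite{NTV} is available, and it also relies on the description of the measures with bounded Riesz transform by D\k{a}browski and Tolsa \cite{DT,To1}. For the Riesz transform in higher codimension, a solution by compactness and improvement of flatness was recently announced in \cite{OAI}; we do not use that method. See \cite{To2} for a survey of the area.

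Our starting point is the following identity. Let $f\in C_c^\infty(\R^{n+1})$ and let $u$ be its Newtonian potential, normalized so that $\nabla u$ is the Riesz transform $\frac{x}{|x|^{n+1}}*f$. Then, with $\omega_n=\HH^n(\Sn)$,
\begin{equation}\label{ident}
\int|\nabla u|^2f\,dx=\frac{n+1}{\omega_n}\iint\frac{|u(x)-u(w)-\nabla u(w)\cdot(x-w)|^2}{|x-w|^{n+3}}\,dw\,f(x)\,dx.
\end{equation}
The numerator vanishes for all $w$ precisely when $u-u(x)$ is homogeneous of degree $1$ about $x$. So, if we think of $f\,dx$ as $\mu$, a bound for the Riesz transform forces $\mu$ to be almost invariant under dilations about most of its points, at most scales. This gives at once the local symmetry condition of David and Semmes, and hence uniform rectifiability.

To handle variable coefficients we read \eqref{ident} as an identity between kernels in three points, and we freeze the matrix at each of the three points. Farag \cite{Fa} showed that the symmetrized Riesz kernel changes sign when $n>1$. The point here is that it is nevertheless the symmetrization of a kernel which is \emph{positive semidefinite} in two of the three variables.

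Several ingredients come from earlier work. The symmetrization, and our treatment of the truncations, follow Melnikov \cite{Me} and Melnikov and Verdera \cite{MV}. The integration by parts in Lemma \ref{lemweiss} is the Rellich-Pohozaev type computation behind the monotonicity formula of Weiss \cite{We}. Square functions which compare a measure with its dilates were used to characterize uniform rectifiability in \cite{CGLT}. The freezing of coefficients comes from \cite{KS,CMT}. What seems to be new is that, on integrating the Weiss-type formula with respect to its center, the source term becomes exactly the left hand side of \eqref{ident}.

Apart from classical elliptic estimates, we quote only Theorems A and B below. The first is purely geometric, and the second is needed only for the ``if'' part.

\section{Preliminaries}

\subsection{General notation}

We write $a\lesssim b$ for $a\le Cb$, and $a\approx b$ if also $b\lesssim a$. The constants may depend on $n,\Lambda,C_h,\alpha,C_0$ and on any parameter shown as a subscript. Balls are open. Since $A$ is bounded, we may decrease $\alpha$, so we assume $0<\alpha<1$.

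A measure $\nu$ has \emph{$n$-growth} if $\nu(B(x,r))\lesssim r^n$ for all $x$ and $r$. AD-regular measures have this property. It implies that $\nu$ has no atoms and, by summing over dyadic annuli, that for $\beta>0$
\begin{equation}\label{growth}
\int_{|x-y|\le r}|x-y|^{\beta-n}\,d\nu(y)\lesssim_\beta r^\beta,\qquad
\int_{|x-y|>r}|x-y|^{-\beta-n}\,d\nu(y)\lesssim_\beta r^{-\beta}.
\end{equation}
We set
$$k(z)=\frac z{|z|^{n+1}},\qquad \Gamma(z)=\frac{|z|^{1-n}}{1-n}\ \text{ if $n\ge2$},\qquad\Gamma(z)=\log|z|\ \text{ if $n=1$},$$
so that $\nabla\Gamma=k$ and $\Delta\Gamma=\omega_n\delta_0$.

\subsection{Carleson sets and uniform rectifiability}

Let $\mu$ be $n$-AD-regular with support $E$. A set $\BB\subset E\times(0,\diam E]$ is \emph{Carleson} if there is a constant $C$ such that
$$\int_0^r\mu\{x\in B(x_0,r):(x,t)\in\BB\}\,\frac{dt}t\le Cr^n\quad\text{for $x_0\in E$ and $0<r\le\diam E$.}$$
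Taking the infimum over all affine hyperplanes $P$, put
$$b\beta(x,t)=\frac1t\inf_P\Big(\sup_{y\in E\cap B(x,t)}\dist(y,P)+\sup_{y\in P\cap B(x,t)}\dist(y,E)\Big).$$

\begin{theora}[Bilateral weak geometric lemma, {\cite[Theorem I.2.4]{DS2}}]
If the set $\{(x,t):b\beta(x,t)>\eta\}$ is Carleson for every $\eta>0$, then $\mu$ is uniformly $n$-rectifiable.
\end{theora}

The version for compact $E$ follows from the one for unbounded sets by adding to $E$ a hyperplane at distance $10\diam E$.

\begin{theorb}[\cite{Da,DS1}; see also {\cite[Section 2.2]{CMT}}]
Let $\mu$ be uniformly $n$-rectifiable, and let $N$ be odd, homogeneous of degree $-n$ and smooth off the origin. Then the operators $f\mapsto\int_{|\cdot-y|>\ve}N(\cdot-y)f(y)\,d\mu(y)$ are bounded in $L^2(\mu)$, with a bound depending only on $\mu$ and on the size of finitely many derivatives of $N$ on $\Sn$.
\end{theorb}

For $0<\delta<1$, let $\BB_\delta$ be the set of pairs $(x,t)\in E\times(0,\diam E]$ such that
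$$\dist(2y-z,E)>\delta t\quad\text{for some }y,z\in E\cap B(x,t).$$
We will use Theorem A through the local symmetry criterion, which is also due to David and Semmes \cite{DS1,DS2}. We recall its proof.

\begin{lemm}\label{lemLS}
If $\BB_\delta$ is Carleson for every $0<\delta<1$, then $\mu$ is uniformly $n$-rectifiable.
\end{lemm}

\begin{proof}
Fix $\eta>0$. By Theorem A, it suffices to find $\delta$ such that $b\beta(x,t)\le\eta$ whenever $t/\delta\le\diam E$ and $(x,t/\delta)\notin\BB_{\delta^2}$. Suppose that there are counterexamples $(x_j,t_j)$ with $\delta_j\to0$. A subsequence of the sets $(E-x_j)/t_j$ converges locally in Hausdorff distance to an unbounded $n$-AD-regular set $F\ni0$, and $2y-F=F$ for every $y\in F$.

Composing the reflections in $0$ and in $y$, we see that the closed group $G=\{v:F+v=F\}$ satisfies $2F\subset G\subset F$. So $G$ has dimension $n$, and therefore it contains a hyperplane $P$ through $0$. Upper regularity prevents $F$ from containing infinitely many equally spaced translates of $P$. Hence $G=P$ and $F=P$, which contradicts $b\beta(x_j,t_j)>\eta$.
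\end{proof}

\subsection{Partial differential equations}

Put $\kappa=2\Lambda^{1/2}$, and let $\cS$ be the open convex set of symmetric matrices with eigenvalues in $(\kappa^{-1},\kappa)$. Define
$$S_x=\Big(\frac{A(x)+A(x)^T}2\Big)^{-1/2}.$$
By \eqref{ell} and \eqref{hol}, we have $S_x\in\cS$ and $|S_x-S_y|\lesssim|x-y|^\alpha$.

We need the following standard facts about $u=\EE_A(\cdot,y)$. It belongs to $W^{1,1}_{loc}(\R^{n+1})$, it satisfies $L_Au=\delta_y$, it is a weak solution away from $y$, and its mean oscillation on $B(y,r)$ is $O(r^{1-n})$. For $n\ge2$ see \cite{HK}, where $|u(x)|\lesssim|x-y|^{1-n}$ is proved. For $n=1$ see \cite{TKB}, where $u\in BMO$ is proved.

The next estimate is well known \cite{KS,CMT,MMPT}. As \cite{KS} deals with periodic coefficients, we include a proof.

\begin{lemm}\label{lemfreeze}
If $0<|x-y|\le R$, then
$$\Big|\nabla_x\EE_A(x,y)+\frac{\det S_x}{\omega_n}\,S_x\,k(S_x(x-y))\Big|\lesssim_R|x-y|^{\alpha-n}.$$
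\end{lemm}

\begin{proof}
Replacing $S_x$ by $S_y$ costs $O(|x-y|^{\alpha-n})$. We may take $y=0$. Let $u=\EE_A(\cdot,0)$, and let $\Theta(x)=-\omega_n^{-1}(\det S_0)\,\Gamma(S_0x)$, which is the fundamental solution of $L_{A(0)}$. We have to show that $|\nabla u-\nabla\Theta|\lesssim|x|^{\alpha-n}$ for $|x|\le R$. All constants may depend on $R$.

The oscillation bound and the interior $C^{1,\alpha}$ estimates \cite[Chapter 8]{GT} give
$$|\nabla u(x)|\lesssim|x|^{-n},\qquad[\nabla u]_{C^\alpha(B(x,|x|/2))}\lesssim|x|^{-n-\alpha}\qquad(0<|x|\le6R).$$
Take $\chi\in C_c^\infty(B(0,3R))$ equal to $1$ on $B(0,2R)$, and set $F=\chi\,(A-A(0))\nabla u$. Then
$$|F(x)|\lesssim|x|^{\alpha-n},\qquad[F]_{C^\alpha(B(x,|x|/2))}\lesssim|x|^{-n},$$
and $L_{A(0)}u=\delta_0+\Div F$ in $B(0,2R)$. Let $u_1=\Theta*\Div F$. Its gradient is $\mathrm{p.v.}\,\nabla^2\Theta*F$ plus a constant matrix times $F$. Since $\nabla^2\Theta$ has mean zero on spheres,
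$$|\nabla u_1(x)|\lesssim|F(x)|+\int_{|z-x|<|x|/2}\frac{|F(z)-F(x)|}{|x-z|^{n+1}}\,dz+\int_{|z-x|\ge|x|/2}\frac{|z|^{\alpha-n}}{|x-z|^{n+1}}\,dz\lesssim|x|^{\alpha-n}.$$
Finally, $u_2=u-\Theta-u_1$ solves the constant coefficient equation $L_{A(0)}u_2=0$ in $B(0,2R)$, and $\|\nabla u_2\|_{L^1(B(0,2R))}\lesssim1$. So $|\nabla u_2|\lesssim1$ for $|x|\le R$, and the lemma follows.
\end{proof}

We can now replace $T_\mu$ by the explicit operator
$$\wt T_{\mu,\ve}f(x)=\int_{|x-y|>\ve}k(S_x(x-y))\,f(y)\,d\mu(y).$$

\begin{coroll}\label{corfreeze}
Let $\mu$ have compact support and $n$-growth. Then $T_\mu$ is bounded in $L^2(\mu)$ if and only if $\wt T_\mu$ is.
\end{coroll}

\begin{proof}
The matrices $(\det S_x)S_x$ and their inverses are uniformly bounded. By \eqref{growth} and Schur's test, the kernel $|x-y|^{\alpha-n}$ defines a bounded operator in $L^2(\mu)$. Now apply Lemma \ref{lemfreeze} with $R=\diam(\supp\mu)$.
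\end{proof}

\section{The dilation energy and the main estimate}

Let $\nu$ be a finite measure with compact support in $\R^{n+1}\setminus\{0\}$. Its potential
$$v(w)=\int\big(\Gamma(w-z)-\Gamma(z)\big)\,d\nu(z)$$
belongs to $W^{1,1}_{loc}(\R^{n+1})$ and satisfies $\Delta v=\omega_n\nu$. We define
$$D\nu(w)=w\cdot\nabla v(w)-v(w),\qquad\QQ(\nu)=\int\frac{|D\nu(w)|^2}{|w|^{n+3}}\,dw\in[0,\infty],$$
and we call $\QQ(\nu)$ the \emph{dilation energy} of $\nu$. If $\nu$ has mass near a point $\xi$ and none near $2\xi$, then some of this energy is present at the scale of $\xi$.

\begin{lemm}\label{lemhole}
Suppose that $|\xi|\ge3\rho>0$ and $\nu(B(2\xi,4\rho))=0$. Then
$$\nu(B(\xi,\rho))^2\lesssim\frac{|\xi|^{2n+4}}{\rho^4}\int_{\rho<|w|<4|\xi|}\frac{|D\nu(w)|^2}{|w|^{n+3}}\,dw.$$
\end{lemm}

\begin{proof}
Take a smooth $\varphi$ with $\chi_{B(\xi,\rho)}\le\varphi\le\chi_{B(\xi,2\rho)}$ and $|\Delta\varphi|\lesssim\rho^{-2}$. For $1\le\lambda\le2$, let
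$$\Phi(\lambda)=\int\frac{v(\lambda w)}\lambda\,\Delta\varphi(w)\,dw=\omega_n\lambda^{-n}\int\varphi(w/\lambda)\,d\nu(w).$$
The second expression gives $\Phi(1)\ge\omega_n\nu(B(\xi,\rho))$ and $\Phi(2)=0$. The first gives
$$\Phi'(\lambda)=\lambda^{-2}\int D\nu(\lambda w)\,\Delta\varphi(w)\,dw.$$
For $w\in B(\xi,2\rho)$ we have $\rho<|\lambda w|<4|\xi|$. Hence
$$\nu(B(\xi,\rho))\lesssim\rho^{-2}\int_{\rho<|w|<4|\xi|}|D\nu(w)|\,dw,$$
and we conclude by Cauchy-Schwarz.
\end{proof}

Theorem \ref{teo1} will follow from the next estimate.

\begin{prop}\label{propmain}
Let $\mu$ have $n$-growth, let $B$ be a ball of radius $r$, and let $\ve>0$. For $x\in B$, denote by $\nu_x$ the image of $\mu|_{\{y\in B:\,|y-x|>\ve\}}$ under the map $y\mapsto S_x(y-x)$. Then
$$\int_B\QQ(\nu_x)\,d\mu(x)\lesssim\int_B|\wt T_{\mu,\ve}\chi_B|^2\,d\mu+(1+r^\alpha)\,\mu(B),$$
with a constant independent of $B$ and $\ve$.
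\end{prop}

\begin{proof}[\bf Proof of Theorem \ref{teo1} using Proposition \ref{propmain}]
Suppose that $T_\mu$ is bounded in $L^2(\mu)$. In this proof the constants may also depend on its norm and on $\diam E$. Fix $0<\delta<1$, $x_0\in E$ and $0<r\le\diam E$, and put $B=B(x_0,7r)$. By Corollary \ref{corfreeze} and Proposition \ref{propmain},
\begin{equation}\label{Qbound}
\int_B\QQ(\nu_x)\,d\mu(x)\lesssim r^n\quad\text{uniformly in $\ve>0$.}
\end{equation}

Let $\BB'$ be the set of pairs $(x,t)\in E\times(0,\diam E]$ such that
$$\dist(2y-x,E)>\delta t/2\quad\text{for some }y\in E\cap B(x,3t).$$
Consider such $x,t,y$, with $x\in B(x_0,3r)$ and $4\ve/\delta<t<r$. Since $y\in E$, we have $|y-x|=|(2y-x)-y|>\delta t/2$. Set
$$\xi=S_x(y-x),\qquad\rho=\frac{\delta t}{8\kappa},\qquad\text{so that}\quad4\rho\le|\xi|\le3\kappa t.$$
Under the map defining $\nu_x$, the preimage of $B(2\xi,4\rho)$ lies in $B(2y-x,\delta t/2)$, which misses $E$. The preimage of $B(\xi,\rho)$ contains $B(y,\rho/\kappa)$, and this ball lies in $B$ at distance more than $\ve$ from $x$. Therefore $\nu_x(B(2\xi,4\rho))=0$ and $\nu_x(B(\xi,\rho))\gtrsim_\delta t^n$. Lemma \ref{lemhole} yields
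$$1\lesssim_\delta\int_{\delta t/(8\kappa)<|w|<12\kappa t}\frac{|D\nu_x(w)|^2}{|w|^{n+3}}\,dw.$$
A given $w$ belongs to this annulus for a set of $t$ of $dt/t$-measure $\log(96\kappa^2/\delta)$. Thus
$$\int_{4\ve/\delta}^r\chi_{\BB'}(x,t)\,\frac{dt}t\lesssim_\delta\QQ(\nu_x)\quad\text{for }x\in E\cap B(x_0,3r).$$
Integrating in $x$, using \eqref{Qbound} and letting $\ve\to0$, we get
\begin{equation}\label{Bprime}
\int_0^r\mu\{x\in B(x_0,3r):(x,t)\in\BB'\}\,\frac{dt}t\lesssim_\delta r^n.
\end{equation}

Now let $(x,t)\in\BB_\delta$, with $y,z$ as in the definition of that set. Then $(x',t)\in\BB'$ for every $x'\in E\cap B(z,\delta t/2)$. So, by lower regularity,
$$\chi_{\BB_\delta}(x,t)\lesssim_\delta t^{-n}\,\mu\{x'\in B(x,2t):(x',t)\in\BB'\}.$$
We integrate this over $B(x_0,r)\times(0,r)$ against $d\mu(x)\,dt/t$. By Fubini, the $n$-growth of $\mu$ and \eqref{Bprime}, the result is $\lesssim_\delta r^n$. Hence $\BB_\delta$ is Carleson, and $\mu$ is uniformly $n$-rectifiable by Lemma \ref{lemLS}.

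Conversely, suppose that $\mu$ is uniformly $n$-rectifiable. We argue as in \cite{CMT}, with the Sobolev embedding in place of spherical harmonics. For $f\in L^2(\mu)$ and $S\in\cS$, let
$$U(x,S)=\int_{|x-y|>\ve}k(S(x-y))\,f(y)\,d\mu(y).$$
The Sobolev embedding on $\cS$ gives, for some $m=m(n)$,
$$|\wt T_{\mu,\ve}f(x)|^2=|U(x,S_x)|^2\lesssim\sum_{|\gamma|\le m}\int_{\cS}|\partial_S^\gamma U(x,S)|^2\,dS.$$
The kernels $z\mapsto\partial_S^\gamma[k(Sz)]$ satisfy the hypotheses of Theorem B uniformly in $S\in\cS$. Integrating in $x$, we find that $\wt T_\mu$ is bounded in $L^2(\mu)$. By Corollary \ref{corfreeze}, so is $T_\mu$.
\end{proof}

\subsection{Scheme of the proof of Proposition \ref{propmain}}

In Section \ref{secq} we write the dilation energy as a quadratic form with an explicit kernel $q(y,z)$. We then show that the difference between $k(y)\cdot k(z)$ and $q(y,z)$ sums to zero over the three vertices of any triangle. In Section \ref{secsym} we integrate this difference over triples of points. The truncation and the variation of $S_x$ leave two error terms, and both are estimated using only the growth of $\mu$.

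\section{The positive kernel}\label{secq}

\subsection{The integration by parts}

\begin{lemm}\label{lemweiss}
Let $f\in C_c^\infty(\R^{n+1})$, $v=\Gamma*f-(\Gamma*f)(0)$, and $D(w)=w\cdot\nabla v(w)-v(w)$. Then
\begin{equation}\label{weiss}
\int\frac{D(w)}{|w|^{n+1}}\,f(w)\,dw=\frac{n+1}{\omega_n}\int\frac{D(w)^2}{|w|^{n+3}}\,dw.
\end{equation}
\end{lemm}

\begin{proof}
We have $D(w)=O(|w|^2)$ near $0$, while $v=O(\log|w|)$ and $\nabla v=O(1/|w|)$ near infinity. So both integrals converge absolutely. Write $w=e^t\theta$ with $\theta\in\Sn$, and $v(w)=e^tg(t,\theta)$. Then
$$D=e^tg_t,\qquad\omega_nf=\Delta v=e^{-t}\big(g_{tt}+(n+1)g_t+ng+\Delta_\theta g\big),\qquad\frac{dw}{|w|^{n+1}}=dt\,d\theta.$$
In particular $\int D^2|w|^{-n-3}\,dw=\iint g_t^2\,d\theta\,dt$. Integrating by parts on the sphere,
$$\omega_n\int\frac{Df}{|w|^{n+1}}\,dw=(n+1)\iint g_t^2\,d\theta\,dt+\int_{-\infty}^\infty W'(t)\,dt,$$
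where
$$W(t)=\frac12\int_{\Sn}\big(g_t^2+ng^2-|\nabla_\theta g|^2\big)\,d\theta.$$
As $t\to+\infty$, the functions $g$, $g_t$ and $\nabla_\theta g$ tend uniformly to $0$, and so $W(t)\to0$. As $t\to-\infty$, we have $g_t\to0$ uniformly and $g(t,\cdot)\to g_0$ in $C^1(\Sn)$, where $g_0(\theta)=\nabla v(0)\cdot\theta$. Since $-\Delta_\theta g_0=ng_0$, again $W(t)\to0$. This proves \eqref{weiss}.
\end{proof}

\begin{rem}
To obtain \eqref{ident}, put $u=\Gamma*f$ and apply \eqref{weiss} with the origin moved to $x$. The left hand side becomes
$$\int\Big(\nabla u(w)\cdot k(w-x)-\frac{u(w)-u(x)}{|w-x|^{n+1}}\Big)f(w)\,dw.$$
Integrate against $f(x)\,dx$. The second term is antisymmetric in $x,w$ and disappears, and the first gives $\int|\nabla u|^2f\,dw$.
\end{rem}

For $\nu=f\,dw$, the left hand side of \eqref{weiss} is the integral against $d\nu(y)\,d\nu(z)$ of
\begin{equation}\label{q0}
k(y)\cdot k(y-z)+\frac{\Gamma(z)-\Gamma(y-z)}{|y|^{n+1}}.
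\end{equation}
For distinct $y,z\ne0$, we let $q(y,z)$ be the symmetric part of this kernel:
\begin{equation}\label{defq}
2q(y,z)=k(y-z)\cdot\big(k(y)-k(z)\big)+\frac{\Gamma(z)-\Gamma(y-z)}{|y|^{n+1}}+\frac{\Gamma(y)-\Gamma(y-z)}{|z|^{n+1}}.
\end{equation}

\begin{lemm}\label{lempos}
If $\nu$ has $n$-growth and compact support in $\R^{n+1}\setminus\{0\}$, then $q\in L^1(\nu\times\nu)$ and
$$\frac{n+1}{\omega_n}\,\QQ(\nu)\le\iint q(y,z)\,d\nu(y)\,d\nu(z).$$
\end{lemm}

\begin{proof}
Let $\nu_\tau$ be the convolution of $\nu$ with a standard mollifier at scale $\tau$. For small $\tau$, these measures have $n$-growth with the same constant as $\nu$, and their supports lie in a fixed compact set $Z\not\ni0$. By Lemma \ref{lemweiss}, they satisfy the claim with equality.

On $Z\times Z$ the kernel $q$ is continuous off the diagonal, and $|q(y,z)|\lesssim_Z|y-z|^{1/2-n}$. By \eqref{growth}, the region $|y-z|\le\eta$ contributes $O(\eta^{1/2})$ to the integral of $|q|$, for $\nu$ and uniformly for $\nu_\tau$. Therefore $\iint q\,d\nu_\tau\,d\nu_\tau\to\iint q\,d\nu\,d\nu$ as $\tau\to0$. Also, the potentials of $\nu_\tau$ converge to that of $\nu$ in $W^{1,1}_{loc}$, so $D\nu_\tau\to D\nu$ in $L^1_{loc}$. Fatou's lemma, applied along a subsequence, finishes the proof.
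\end{proof}

\subsection{The three-point identity}

Define the symmetric kernel
$$H(y,z)=k(y)\cdot k(z)-q(y,z).$$

\begin{lemm}\label{lemcyc}
For any three distinct points $x,y,z$,
$$H(y-x,z-x)+H(z-y,x-y)+H(x-z,y-z)=0.$$
\end{lemm}

\begin{proof}
By \eqref{q0}, twice the sum of the three terms involving $q$ equals the sum of
$$k(x-y)\cdot k(z-y)+\frac{\Gamma(z-x)-\Gamma(z-y)}{|x-y|^{n+1}}$$
over the six permutations of $x,y,z$. The fraction changes sign when $x$ and $y$ are exchanged, so the fractions cancel in pairs. What remains is twice the sum of the three terms of the form $k\cdot k$.
\end{proof}

Next we estimate $H_S(y,z):=H(Sy,Sz)$ together with its dependence on $S$. For a function $F$ of $S\in\cS$, write $\|F\|=\sup_{\cS}(|F|+|\nabla_SF|)$. This norm is submultiplicative. Since $\cS$ is convex, it also controls the Lipschitz constant of $F$.

\begin{lemm}\label{lemsize}
Let $s$ and $\ell$ be the smallest and the largest of the numbers $|y|$, $|z|$, $|y-z|$, and assume $s>0$. Then
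$$\|H_S(y,z)\|\lesssim\Big(\frac{|y-z|}\ell\Big)^\alpha\frac1{s^n\ell^n}.$$
\end{lemm}

\begin{proof}
The functions $k(Sw)$ and $\nabla_w[\Gamma(Sw)]$ are smooth in $(S,w)$ for $w\ne0$, and homogeneous of degree $-n$ in $w$. The same is true of their derivatives in $S$. Hence $\|k(Sw)\|\lesssim|w|^{-n}$, and similarly $\||Sw|^{-n-1}\|\lesssim|w|^{-n-1}$. Integrating along a suitable path from $w$ to $w'$, we get, for $|w|\approx|w'|$,
\begin{equation}\label{mv1}
\|k(Sw)-k(Sw')\|\lesssim\frac{|w-w'|}{|w|^{n+1}},\qquad\|\Gamma(Sw)-\Gamma(Sw')\|\lesssim\frac{|w-w'|}{|w|^n},
\end{equation}
and, for $|w|\lesssim|w'|$,
\begin{equation}\label{mv2}
\|\Gamma(Sw)-\Gamma(Sw')\|\lesssim|w|^{1-n}\log\big(2+|w'|/|w|\big).
\end{equation}
By symmetry we may assume $|y|\le|z|$, so that $\ell\approx|z|$. We estimate in turn the product $k(Sy)\cdot k(Sz)$ and the three terms of \eqref{defq}, evaluated at $(Sy,Sz)$.

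Suppose first that $|y-z|\le|z|/2$. Then $s=|y-z|$ and $|y|\approx\ell$. We use \eqref{mv1} for the first term of \eqref{defq} and \eqref{mv2} for the other two. Since $\alpha<1\le n$, we obtain
$$\|H_S(y,z)\|\lesssim\frac1{\ell^{2n}}+\frac s{s^n\ell^{n+1}}+\frac{s^{1-n}\log(2+\ell/s)}{\ell^{n+1}}\lesssim\Big(\frac s\ell\Big)^\alpha\frac1{s^n\ell^n}.$$

Suppose now that $|y-z|>|z|/2$. Then $|y-z|\approx\ell$ and $|y|\approx s$. The product and the first term of \eqref{defq} are $O(s^{-n}\ell^{-n})$. For the second term we use \eqref{mv1} with $w=z$ and $w'=z-y$, recalling that $\Gamma$ is even. For the third we use \eqref{mv2}. This gives
$$\|H_S(y,z)\|\lesssim\frac1{s^n\ell^n}+\frac s{\ell^ns^{n+1}}+\frac{s^{1-n}\log(2+\ell/s)}{\ell^{n+1}}\lesssim\frac1{s^n\ell^n},$$
as required.
\end{proof}

\section{The symmetrization argument}\label{secsym}

\begin{proof}[\bf Proof of Proposition \ref{propmain}]
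Each $\nu_x$ has $n$-growth and compact support away from $0$, and $\int k\,d\nu_x=-\wt T_{\mu,\ve}\chi_B(x)$. So Lemma \ref{lempos} and the definition of $H$ give
$$\frac{n+1}{\omega_n}\,\QQ(\nu_x)\le|\wt T_{\mu,\ve}\chi_B(x)|^2-\iint H\,d\nu_x\,d\nu_x.$$
Let $X=\{(x,y,z)\in B^3:|x-y|>\ve,\ |x-z|>\ve\}$ and $\mu^3=\mu\times\mu\times\mu$. After integrating in $x$, it remains to prove that
\begin{equation}\label{goal}
\Big|\int_XH_{S_x}(y-x,z-x)\,d\mu^3\Big|\lesssim(1+r^\alpha)\,\mu(B).
\end{equation}
The set $\{y=z\}$ is $\mu^3$-null, and we ignore it. Denote by $s$ and $\ell$ the lengths of the shortest and the longest side of the triangle $xyz$. We split $X$ into
$$X_1=X\cap\{|y-z|\le\ve\}\qquad\text{and}\qquad X_2=\{(x,y,z)\in B^3:s>\ve\}.$$

\medskip
\noindent{\bf Estimate on $X_1$.}
Here $s=|y-z|$ and $\ell\ge|x-y|$. By Lemma \ref{lemsize} and \eqref{growth}, the integral of $|H_{S_x}(y-x,z-x)|$ over $X_1$ is at most a constant times
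$$\int_B\Big(\int_{|z-y|\le\ve}|z-y|^{\alpha-n}\,d\mu(z)\Big)\Big(\int_{|x-y|>\ve}|x-y|^{-\alpha-n}\,d\mu(x)\Big)\,d\mu(y)\lesssim\mu(B).$$

\medskip
\noindent{\bf Estimate on $X_2$.}
The integrand is bounded on $X_2$, and $X_2$ is invariant under permutations of the variables. So the integral over $X_2$ equals $\frac13\int_{X_2}\Sigma\,d\mu^3$, where
$$\Sigma=H_{S_x}(y-x,z-x)+H_{S_y}(z-y,x-y)+H_{S_z}(x-z,y-z).$$
This function is symmetric in $x,y,z$, so it suffices to integrate $|\Sigma|$ over the region where $s=|y-z|$.

If $S_x$ and $S_z$ are both replaced by $S_y$, the sum vanishes, by Lemma \ref{lemcyc} applied to the points $S_yx$, $S_yy$, $S_yz$. Consequently, by Lemma \ref{lemsize},
\begin{align*}
|\Sigma|&\le|S_x-S_y|\,\|H_S(y-x,z-x)\|+|S_z-S_y|\,\|H_S(x-z,y-z)\|\\
&\lesssim\ell^\alpha\Big(\frac s\ell\Big)^\alpha\frac1{s^n\ell^n}+\frac{s^\alpha}{s^n\ell^n}
\ \lesssim\ |y-z|^{\alpha/2-n}\,|x-y|^{\alpha/2-n}.
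\end{align*}
By \eqref{growth}, the integral of the last expression over $B^3$ is $\lesssim r^\alpha\mu(B)$. This proves \eqref{goal}. The proofs of Proposition \ref{propmain} and Theorem \ref{teo1} are complete.
\end{proof}

\begin{rem}
When $A$ is the identity, $\Sigma$ vanishes and Lemma \ref{lemfreeze} is not needed. Then no constant depends on $\diam E$, and the argument proves the theorem of \cite{NTV} for all $n$-AD-regular measures in $\R^{n+1}$, whether or not the support is compact.
\end{rem}

\end{document}
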